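\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ess}{\operatorname{ess}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Rate of convergence in the integer Chebyshev problem]
{Approximate roots of integer polynomials and the rate of convergence in the integer Chebyshev problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

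\begin{abstract}
Let $K\subset\CC^d$ be a compact set with H\"older continuous extremal function, let $\mu_n(K)$ be the least uniform norm on $K$ of a nonzero integer polynomial of degree at most $n$, and let $t(K):=\lim \mu_n(K)^{1/n}$ be the integer Chebyshev constant. We prove that
$$
t(K)^n\leq \mu_n(K)\leq t(K)^n\exp\left(Cn^{1-1/d}(\log n)^{1/d}\right),\qquad n\geq 2,
$$
with an effective constant $C$. In particular, $\mu_n([0,1])$ is within a polynomial factor of $t([0,1])^n$. The proof shows that every integer polynomial has approximate roots of all orders which again have integer coefficients, with a loss that does not depend on its degree or height. The same estimate holds with weights, and it gives an a priori bound on the degree of the auxiliary polynomial needed to approach the essential minimum of a height on projective space. We also obtain a power saving for small sections of positive hermitian line bundles on arithmetic varieties of any dimension.
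\end{abstract}

\maketitle

\section*{Contents}
{\it
\quad Introduction
\begin{enumerate}
\item[1.] Holomorphic extension and approximate roots with real coefficients
\item[2.] Chebyshev constants and successive minima
\item[3.] Approximate roots with integer coefficients
\item[4.] Integer Chebyshev constants and essential minima
\item[5.] Small sections on arithmetic varieties
\end{enumerate}
\quad References
}

\section*{Introduction}

For a compact set $K\subset\CC^d$, we set $\|p\|_K:=\max_K|p|$ and
$$
\mu_n(K):=\inf\left\{\|p\|_K:\ p\in\ZZ[z_1,\ldots,z_d],\ p\neq0,\ \deg p\leq n\right\}.
$$
This sequence is submultiplicative, so the {\it integer Chebyshev constant}
$$
t(K):=\lim_{n\to\infty}\mu_n(K)^{1/n}=\inf_{n\geq1}\mu_n(K)^{1/n}
$$
exists. Every integer polynomial gives an upper bound for $t(K)$. Submultiplicativity does not say how large the degree must be for such a bound to be accurate, since a polynomial of enormous degree could be much better than all its predecessors. To our knowledge, no rate of convergence was known, even for $K=[0,1]$. The same problem arises for lower bounds on the essential minimum of a height function, which are also obtained from auxiliary polynomials. Our goal is to prove a power rate of convergence in every dimension, with the best possible exponent in dimension one.

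We work with homogeneous polynomials, or {\it forms}, in $x=(x_0,\ldots,x_d)$, where $d\geq1$. The forms of degree $n$ with coefficients in a ring $R$, together with $0$, make up the module $\cH_n(R)$. We write $\|x\|:=\max_i|x_i|$ and
$$
M(F;x,r):=\max\{|F(y)|:\ y\in\CC^{d+1},\ \|y-x\|\leq r\}.
$$

In Section 1, we use the Ohsawa--Takegoshi theorem to extract an approximate $k$-th root of a real form, with control of its initial term. In Section 2, we deduce that the product of the successive minima of the lattice $\cH_N(\ZZ)$, for a weighted uniform norm, is nearly as small as the asymptotic behavior in large degrees predicts. A sumset inequality shows that the individual minima cannot be appreciably smaller than predicted. Taken together, these two facts force the first minimum to be small.

In Section 3, we prove the main result. Let $S\neq 0$ be an integer form of degree $n\geq 1$, let $1\leq h\leq m$ be integers, and let $0<r\leq1$. Then there is a nonzero integer form $P$ of degree $m+h$ such that
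$$
|P(x)|\leq \left(\frac{2m}{r}\right)^{C_d(m/h)^{d-1}}M(S;x,r)^{m/n},\qquad \|x\|=1.
$$
The constant $C_d$ depends only on $d$. Thus the loss is independent of $S$ and $n$.

In Section 4, we apply this to nearly extremal polynomials of very large degree. If the extremal function of $K$ is H\"older continuous, as it is for intervals and cubes, we obtain
$$
0\leq \frac1n\log\mu_n(K)-\log t(K)\leq C\left(\frac{\log n}{n}\right)^{1/d},\qquad n\geq2.
$$
In the classical case, there is an effective absolute constant $C$ with
$$
t([0,1])^n\leq\mu_n([0,1])\leq n^C\,t([0,1])^n,\qquad n\geq 2.
$$
The weighted version applies to heights on $\PP^d$ given by a H\"older metric at the archimedean place. It shows that an auxiliary form of degree $O(\epsilon^{-d}\log(1/\epsilon))$ suffices to come within $\epsilon$ of the essential minimum. For instance, only $O(\epsilon^{-1}\log(1/\epsilon))$ algebraic numbers have Zhang--Zagier height at least $\epsilon$ below the essential minimum.

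In the last section, we treat positive hermitian line bundles on arithmetic varieties of relative dimension $d$, where we obtain the rate $(\log n/n)^{1/(d+1)}$.

We remark that, for $d=1$, the estimate of Section 4 is optimal in the weighted setting, apart from the logarithm. We do not know the best exponent for $d\geq2$, nor in Section 5. We do not determine $t([0,1])$ or improve its numerical bounds.

The integer Chebyshev problem goes back to Hilbert \cite{H} and Fekete \cite{F}. For bounds on $t([0,1])$, see \cite{A}, \cite{BE}, \cite{P}, \cite{NG}, and for the computation of extremal polynomials, see \cite{HS}, \cite{HH}. The problem in several variables was studied by Borwein and Pritsker \cite{BP}. Balla\"y \cite{Ba} and Qu and Yin \cite{QY} proved that small sections recover the essential minimum in the limit; see \cite{QYa} for the relation with $t(K)$. The closest work is that of Burgos Gil, Menares, Qu and Sombra \cite{BMQS}, who proved that the essential minimum on $\PP^1$ is a computable number and asked for a practical algorithm. Our results add an a priori degree bound, in all dimensions, although they do not make the computation practical.

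Several ingredients of the proof come from earlier work. Applying Minkowski's theorem after removing prescribed factors is the method of \cite{A}, \cite{BE}, \cite{P}. Successive minima of weighted lattices of polynomials in one variable are central to Smith's construction of algebraic integers with a prescribed distribution \cite{S}, and to its quantitative form \cite{OS}. Chebyshev constants indexed by initial monomials are due to Zaharjuta \cite{Z}, and were related to volumes of balls of sections by Witt Nystr\"om \cite{WN} and Yuan \cite{Y}. We use the multiplicativity of the filtration by minima as in Boucksom and Chen \cite{BC}. The way we use holomorphic extension follows Demailly's approximation theorem \cite{D}.

\section{Holomorphic extension and approximate roots with real coefficients}

In this section, we record two inequalities for local maxima of polynomials and construct approximate roots with a prescribed initial term. In Sections 1--3, the letter $C$ denotes effectively computable positive constants which depend only on $d$ and may change from line to line.

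\begin{lemma}\label{local}
Let $F,G$ be polynomials on $\CC^{d+1}$, with $\deg F\leq n$, and let $x\in\CC^{d+1}$.
\begin{enumerate}
\item[(i)] If $0<r\leq R$, then $M(F;x,R)\leq (R/r)^nM(F;x,r)$.
\item[(ii)] If $\delta,r>0$, then $|G(x)|\,M(F;x,\delta)\leq(1+\delta/r)^nM(FG;x,r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $v$ with $\|v\|\leq1$, and set $f(\zeta):=F(x+\zeta v)$ and $g(\zeta):=G(x+\zeta v)$. The maximum principle for $f(\zeta)/\zeta^n$ on $|\zeta|\geq r$ gives $|f(R)|\leq (R/r)^n\max_{|\zeta|=r}|f|$. Taking the maximum over $v$ proves (i).

For (ii), let ${\mathfrak m}(p)$ be the geometric mean of $|p|$ on the circle $|\zeta|=r$. It is multiplicative, and ${\mathfrak m}(\zeta-a)=\max(r,|a|)$. Factoring $f$ and $g$, we obtain $|g(0)|\leq{\mathfrak m}(g)$ and $|f(\delta)|\leq(1+\delta/r)^n{\mathfrak m}(f)$. Since ${\mathfrak m}(fg)\leq M(FG;x,r)$, it remains to multiply these inequalities and take the maximum over $v$.
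\end{proof}

Let $A_n:=\{\alpha\in\ZZ_+^{d+1}:\ \alpha_0+\cdots+\alpha_d=n\}$ and $D_n:=\#A_n=\binom{n+d}{d}$. We order $A_n$ lexicographically, comparing first $\alpha_d$, then $\alpha_{d-1}$, and so on. For a nonzero form $F$, let $\nu(F)$ be the least exponent which occurs in $F$. Then $\nu(FG)=\nu(F)+\nu(G)$. By Gaussian elimination, $\nu$ takes exactly $\dim V$ values on the nonzero elements of a subspace $V\subset\cH_n(\RR)$. We say that $F$ is {\it $\alpha$-monic} if $\nu(F)=\alpha$ and the coefficient of $x^\alpha$ is $1$.

We need the Ohsawa--Takegoshi theorem \cite{OT}, with the constant of B\l ocki \cite{Bl}, for the unit polydisc. If $\varphi$ is plurisubharmonic on $\DD^{d+1}$ and $f$ is holomorphic on $\DD^d=\DD^{d+1}\cap\{x_d=0\}$, then $f$ has a holomorphic extension $g$ to $\DD^{d+1}$ such that
\begin{equation}\label{OT}
\int_{\DD^{d+1}}|g|^2e^{-\varphi}\leq\pi\int_{\DD^d}|f|^2e^{-\varphi},
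\end{equation}
provided that the right-hand side is finite. The integrals are taken with respect to Lebesgue measure.

\begin{lemma}\label{realroot}
Let $\alpha\in A_N$, $k\geq1$, and let $F\in\cH_{kN}(\RR)$ be $k\alpha$-monic. Then there is an $\alpha$-monic $f\in\cH_N(\RR)$ such that
$$
|f(x)|\leq(2/\rho)^{d+1}M(F;x,\rho)^{1/k},\qquad \|x\|=1,\quad 0<\rho\leq1.
$$
\end{lemma}
\begin{proof}
We first show, by induction on $d\geq0$, that there is a real $\alpha$-monic form $f$ with
\begin{equation}\label{L2}
\int_{\DD^{d+1}}|f|^2|F|^{-2/k}\leq\pi^{d+1}.
\end{equation}
If $d=0$, then $F=x_0^{kN}$ and we take $f=x_0^N$. If $d\geq1$, write $F=x_d^{k\alpha_d}G$ and $\alpha':=(\alpha_0,\ldots,\alpha_{d-1})$. The restriction of $G$ to $x_d=0$ is $k\alpha'$-monic. Let $f'$ be the $\alpha'$-monic form associated with this restriction by the induction hypothesis. Applying \eqref{OT} with $\varphi=\frac2k\log|G|$, we extend $f'$ to a holomorphic function $g$ with $\int_{\DD^{d+1}}|g|^2|G|^{-2/k}\leq\pi^{d+1}$.

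The weight is invariant under $x\mapsto e^{i\theta}x$ and $x\mapsto\bar x$. Hence the integral does not increase if we replace $g$ by its homogeneous part of degree $N-\alpha_d$, and then by $\frac12(g(x)+\overline{g(\bar x)})$. Neither operation changes the restriction $f'$. The form $f:=x_d^{\alpha_d}g$ is now real and $\alpha$-monic, and it satisfies \eqref{L2}.

The integrand in \eqref{L2} is homogeneous of degree zero, so its integral over the polydisc of radius $2$ is at most $(4\pi)^{d+1}$. If $\|x\|=1$ and $\rho\leq 1$, the submean inequality gives
$$
|f(x)|^2\leq\frac1{(\pi\rho^2)^{d+1}}\int_{\|y-x\|<\rho}|f(y)|^2\leq\frac{(4\pi)^{d+1}}{(\pi\rho^2)^{d+1}}\,M(F;x,\rho)^{2/k},
$$
which is the required estimate.
\end{proof}

\section{Chebyshev constants and successive minima}

In this section, we show that if there are many small integer forms in large degrees, then there is a small one in a fixed degree. We begin with a sumset inequality, proved by the standard compression method (see \cite{BL}, \cite{GT}). For a finite set $A\subset\ZZ^d$, the symbol $kA$ denotes the $k$-fold sum $A+\cdots+A$.

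\begin{lemma}\label{sumset}
If $A\subset\{0,1,\ldots,N\}^d$ and $k\geq1$, then
$$
\#(kA)\geq k^d\left(\#A-d(N+1)^{d-1}\right).
$$
\end{lemma}
\begin{proof}
For a finite $B\subset\ZZ_+^d$, define $c_i(B)$ as follows: on each line parallel to the $i$-th axis, replace the points of $B$ by the initial segment of $\ZZ_+$ with the same cardinality. A sum of nonempty subsets of $\ZZ$ with cardinalities $a_1,\ldots,a_k$ has at least $1+\sum_j(a_j-1)$ elements. Hence $k\,c_i(B)\subset c_i(kB)$, and so $\#(k\,c_i(B))\leq\#(kB)$.

A compression which changes a set decreases the sum of all the coordinates of its points. After finitely many compressions, $A$ therefore becomes a set $B\subset\{0,\ldots,N\}^d$ which is fixed by every $c_i$, with $\#B=\#A$ and $\#(kB)\leq\#(kA)$. If $\beta\in B$ has no zero coordinate, then $\beta-\{0,1\}^d\subset B$, and so $k\beta-\{0,\ldots,k-1\}^d\subset kB$. These cubes are disjoint for distinct $\beta$. Since at most $d(N+1)^{d-1}$ points of $B$ have a zero coordinate, the lemma follows.
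\end{proof}

Recall Minkowski's second theorem. If a norm on $\RR^D$ has unit ball $B$, and $\lambda_1\leq\cdots\leq\lambda_D$ are the successive minima of $\ZZ^D$ for this norm, then
\begin{equation}\label{Mink}
2^D/D!\leq\lambda_1\cdots\lambda_D\,\vol(B)\leq2^D.
\end{equation}

\begin{lemma}\label{cheb}
Fix a norm on $\cH_n(\RR)$. Let $\tau(\alpha)$ be the least norm of an $\alpha$-monic form, and let $\lambda_1,\ldots,\lambda_{D_n}$ be the successive minima of $\cH_n(\ZZ)$. Then
$$
\Big|\sum_{i=1}^{D_n}\log\lambda_i-\sum_{\alpha\in A_n}\log\tau(\alpha)\Big|\leq\log(D_n!).
$$
\end{lemma}
\begin{proof}
Use the coefficients as coordinates, and write $D=D_n$. Choose $\alpha$-monic forms $f_\alpha$ of norm $\tau(\alpha)$. Their matrix is unitriangular, and the unit ball $B$ contains the convex hull of the vectors $\pm f_\alpha/\tau(\alpha)$. Thus $\vol(B)\geq2^D/(D!\prod\tau(\alpha))$.

If two elements of $B$ have the same coefficients at all exponents preceding $\alpha$, then their coefficients at $\alpha$ differ by at most $2/\tau(\alpha)$. Fubini's theorem gives $\vol(B)\leq2^D/\prod\tau(\alpha)$. Now apply \eqref{Mink}.
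\end{proof}

Let $N\geq1$ be an integer and let $0<\rho\leq1/(2N)$. An {\it $(N,\rho)$-weight} is a continuous function $W:\CC^{d+1}\setminus\{0\}\to(0,\infty)$ such that $W(\zeta x)=|\zeta|^NW(x)$ for $\zeta\in\CC\setminus\{0\}$, and
\begin{align}
W(y)&\leq e\,W(x)&&\text{if }\ \|x\|=1,\ \|y-x\|\leq\rho,\label{W1}\\
W(y)&\leq\rho^{-N}W(x)&&\text{if }\ \|x\|=\|y\|=1.\label{W2}
\end{align}
For $F\in\cH_{kN}(\RR)$, we set $\|F\|_k:=\max_{\|x\|=1}|F(x)|/W(x)^k$. Note that $\|FG\|_{k+k'}\leq\|F\|_k\|G\|_{k'}$. For $s\in\RR$, we define
$$
\cN_k(s):=\dim\operatorname{span}\{F\in\cH_{kN}(\ZZ):\ \|F\|_k\leq e^{ks}\}.
$$

\begin{theorem}\label{transfer}
Let $W$ be an $(N,\rho)$-weight and assume that
$$
\limsup_{k\to\infty}k^{-d}\cN_k(s_0)\geq v>0
$$
for some $s_0\in\RR$. Then there is a nonzero $f\in\cH_N(\ZZ)$ such that
$$
\log\|f\|_1\leq s_0+C\,\frac{N^d}{v}\log\frac1\rho.
$$
\end{theorem}
\begin{proof}
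Put $\ell:=\log(1/\rho)\geq\log(2N)$. Multiplying $W$ by a constant shifts $s_0$ and $\log\|f\|_1$ by the same amount, so we may assume that $\min_{\|x\|=1}W(x)=1$. Let $\tau_k(\beta)$ and $\lambda_{k,i}$ be the numbers of Lemma \ref{cheb} for the norm $\|\cdot\|_k$. Monomials have norm at most $1$. By Cauchy's inequality and \eqref{W2}, each coefficient of a form $F$ has modulus at most $e^{kN\ell}\|F\|_k$. Therefore
\begin{equation}\label{range}
e^{-kN\ell}\leq\tau_k(\beta)\leq1\qquad\text{and}\qquad e^{-kN\ell}\leq\lambda_{k,i}\leq1.
\end{equation}

First, we compare the Chebyshev constants in degrees $N$ and $kN$. Apply Lemma \ref{realroot} to a $k\alpha$-monic form of least norm. In view of \eqref{W1}, we obtain
\begin{equation}\label{down}
\tau_1(\alpha)\leq e\,(2/\rho)^{d+1}\,\tau_k(k\alpha)^{1/k},\qquad\alpha\in A_N,\quad k\geq1.
\end{equation}
Let $I$ be the set, possibly empty, of those $\alpha\in A_N$ all of whose coordinates are at least $d$. Then $\#I\geq D_N-CN^{d-1}\geq N^d/d!-CN^{d-1}$. For $\alpha\in I$, put
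$$
Q_\alpha:=\{\beta\in A_{kN}:\ |\beta_i-k\alpha_i|<k/2\ \text{ for }\ 1\leq i\leq d\}.
$$
Any integers $\beta_1,\ldots,\beta_d$ satisfying these inequalities are positive and have sum at most $kN$, so they determine an element of $Q_\alpha$. Hence the sets $Q_\alpha$ have a common cardinality $q_k$, with $q_k/k^d\to1$. They are pairwise disjoint, and $Q_\alpha$ is invariant under $\beta\mapsto2k\alpha-\beta$. Multiplying monic forms and using \eqref{down} with $2k$ in place of $k$, we find that
$$
\log\tau_k(\beta)+\log\tau_k(2k\alpha-\beta)\geq\log\tau_{2k}(2k\alpha)\geq2k\,(\log\tau_1(\alpha)-C\ell),\qquad \beta\in Q_\alpha.
$$
Summing over $Q_\alpha$ gives
$$
\sum_{\beta\in Q_\alpha}\log\tau_k(\beta)\geq kq_k(\log\tau_1(\alpha)-C\ell).
$$
As $k\to\infty$, the number of $\beta\in A_{kN}$ which lie in no $Q_\alpha$ is at most $k^d(CN^{d-1}+o(1))$. For these we use the lower bound in \eqref{range}. Since $\log\tau_1(\alpha)\leq0$ for $\alpha\notin I$, we conclude that
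$$
\liminf_{k\to\infty}\frac1{k^{d+1}}\sum_{\beta\in A_{kN}}\log\tau_k(\beta)\geq\sum_{\alpha\in A_N}\log\tau_1(\alpha)-CN^d\ell.
$$

We have $\log(D_{kN}!)=o(k^{d+1})$ and $\log(D_N!)\leq CN^d\ell$. By Lemma \ref{cheb}, the last inequality remains true, with another $C$, when the Chebyshev constants are replaced by the successive minima. Moreover, $\cN_k(s)$ is the number of indices $i$ with $\lambda_{k,i}\leq e^{ks}$, so \eqref{range} implies
$$
-\frac1k\sum_i\log\lambda_{k,i}=\int_{-N\ell}^0\cN_k(s)\,ds.
$$
Consequently,
\begin{equation}\label{mass}
\limsup_{k\to\infty}\int_{-N\ell}^0\left(k^{-d}\cN_k(s)-\cN_1(s)\right)ds\leq CN^d\ell.
\end{equation}

Next, we bound the integrand from below. Let $V$ be the span of the forms $f\in\cH_N(\ZZ)$ with $\|f\|_1\leq e^s$, and let $A$ be the set of values of $\nu$ on $V\setminus\{0\}$. Every product of $k$ elements of $V$ lies in the space whose dimension is $\cN_k(s)$. Hence $\cN_k(s)\geq\#(kA)$. Dropping the coordinate $\alpha_0$ and applying Lemma \ref{sumset}, we obtain
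\begin{equation}\label{mono}
k^{-d}\cN_k(s)-\cN_1(s)\geq-d(N+1)^{d-1},\qquad s\in\RR.
\end{equation}

Finally, let $s_1:=\log\lambda_{1,1}\leq0$. We may assume that $s_1>s_0$. Since $v>0$, relation \eqref{range} shows that $s_0\geq-N\ell$. On $[s_0,s_1)$, we have $\cN_1(s)=0$ and $\cN_k(s)\geq\cN_k(s_0)$. Using \eqref{mono} on the rest of $[-N\ell,0]$, we deduce from \eqref{mass} that
$$
v(s_1-s_0)\leq CN^d\ell+d(N+1)^{d-1}N\ell.
$$
Any integer form of norm $\lambda_{1,1}$ has the required property.
\end{proof}

\section{Approximate roots with integer coefficients}

In this section, we prove the main theorem. We take the root of the highly repeated factors exactly. The remaining factor is coprime to a combination of its derivatives of low order, and this produces the large family of small forms required by Theorem \ref{transfer}.

\begin{lemma}\label{coprime}
Let $n,b\geq1$, and let $T\in\cH_{nb}(\ZZ)$ be a nonzero form whose irreducible factors over $\QQ$ all have multiplicity less than $n$. Then there is $T^*\in\cH_{nb}(\ZZ)$, coprime to $T$ in $\QQ[x]$, such that
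$$
|T^*(x)|\leq\left(\frac{4(d+1)^2b}{\delta}\right)^{n}M(T;x,\delta),\qquad\|x\|=1,\quad0<\delta\leq1.
$$
\end{lemma}
\begin{proof}
Consider the forms
$$
G_{i,j,a}:=\frac{x_i^a}{a!}\,\frac{\partial^aT}{\partial x_j^a}\in\cH_{nb}(\ZZ),\qquad0\leq i,j\leq d,\quad1\leq a<n.
$$
By Cauchy's inequality, $|G_{i,j,a}(x)|\leq\delta^{-n}M(T;x,\delta)$ when $\|x\|=1$.

Let $Q$ be an irreducible factor of $T$, of multiplicity $a$. Choose $j$ with $\partial Q/\partial x_j\neq0$, and choose $i$ such that $Q$ does not divide $x_i$. Then
$$
G_{i,j,a}\equiv x_i^a\,(\partial Q/\partial x_j)^a\,(T/Q^a)\not\equiv0\pmod Q.
$$
Thus the rational vectors $(c_{i,j,a})$ for which $Q$ divides $\sum c_{i,j,a}G_{i,j,a}$ lie in a hyperplane. There are at most $nb$ factors $Q$, and a product of at most $nb$ nonzero linear forms cannot vanish at all the points with coordinates in $\{0,1,\ldots,nb\}$. Hence some combination $T^*=\sum c_{i,j,a}G_{i,j,a}$ with integers $0\leq c_{i,j,a}\leq nb$ is coprime to $T$. The sum of these integers is at most $(d+1)^2n^2b\leq(4(d+1)^2b)^n$, which gives the estimate.
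\end{proof}

\begin{theorem}\label{main}
For each $d\geq1$, there is an effectively computable constant $C_d$ with the following property. Let $S\in\cH_n(\ZZ)$ be nonzero, with $n\geq1$, let $1\leq h\leq m$ be integers, and let $0<r\leq1$. Then there is a nonzero $P\in\cH_{m+h}(\ZZ)$ such that
$$
|P(x)|\leq\left(\frac{2m}{r}\right)^{C_d(m/h)^{d-1}}M(S;x,r)^{m/n},\qquad\|x\|=1.
$$
\end{theorem}
\begin{proof}
By unique factorization in $\ZZ[x]$, we can write
$$
S^m=G^nT,
$$
where $G,T$ are integer forms and every nonconstant irreducible factor of $T$ has multiplicity less than $n$. Then $\deg T=nb$, where $b:=m-\deg G$. If $b=0$, then $T$ is a nonzero integer, so $|G|\leq|S|^{m/n}$ and we take $P:=x_0^hG$.

Assume that $b\geq1$, and set
$$
h':=\min(h,b),\qquad N:=b+h',\qquad\delta:=\frac rm,\qquad\rho:=\frac{\delta}{3N},
$$
and
$$
W(x):=\|x\|^{h'}M(T;x,\delta\|x\|)^{1/n},\qquad x\neq0.
$$
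We claim that $W$ is an $(N,\rho)$-weight. It is positive and continuous, and $W(\zeta x)=|\zeta|^NW(x)$. Let $\|x\|=1$. If $\|y-x\|\leq\rho$, then the polydisc with center $y$ and radius $\delta\|y\|$ lies in the one with center $x$ and radius $\delta+2\rho$. Lemma \ref{local}(i) gives
$$
W(y)\leq(1+\rho)^{h'}(1+2\rho/\delta)^bW(x)\leq(1+1/N)^NW(x)\leq e\,W(x).
$$
If $\|y\|=1$, the same argument with radius $3$ gives $W(y)\leq(3/\delta)^bW(x)\leq\rho^{-N}W(x)$. This proves the claim.

Let $T^*$ be given by Lemma \ref{coprime}, and put $s_0:=\log(4(d+1)^2b/\delta)>0$. When $\|x\|=1$, both $|T(x)|$ and $|T^*(x)|$ are at most $e^{ns_0}W(x)^n$. Let $k=jn$, where $j$ is a large integer. Choose a set $\mathcal B$ of monomials of degree $kh'$ which is a basis of $\cH_{kh'}(\QQ)$ modulo the multiples of $T$. The forms
$$
T^{j-i}(T^*)^ig,\qquad0\leq i\leq j,\quad g\in\mathcal B,
$$
belong to $\cH_{kN}(\ZZ)$, and their norms $\|\cdot\|_k$ are at most $e^{ks_0}$.

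These forms are linearly independent. Indeed, suppose that $\sum_iT^{j-i}(T^*)^ig_i=0$, with each $g_i$ in the rational span of $\mathcal B$. Then $T$ divides $(T^*)^jg_j$. By coprimality, $T$ divides $g_j$, and so $g_j=0$. Dividing the relation by $T$ and repeating the argument, we find that every $g_i$ is zero. Therefore, as $j\to\infty$,
$$
\cN_k(s_0)\geq(j+1)\left(D_{kh'}-D_{kh'-nb}\right)=(v+o(1))k^d,\qquad\text{where }\ v:=\frac{b\,(h')^{d-1}}{(d-1)!}.
$$

Since $N\leq2b$ and $b/h'\leq m/h$, we have $N^d/v\leq C(m/h)^{d-1}$. Moreover, $s_0$ and $\log(1/\rho)$ are at most $C\log(2m/r)$. By Theorem \ref{transfer}, there is a nonzero $f\in\cH_N(\ZZ)$ such that
\begin{equation}\label{f}
|f(x)|\leq\left(\frac{2m}r\right)^{C(m/h)^{d-1}}M(T;x,\delta)^{1/n},\qquad\|x\|=1.
\end{equation}
On the other hand, Lemma \ref{local}(ii) gives
\begin{equation}\label{G}
|G(x)|^nM(T;x,\delta)\leq(1+1/m)^{nb}M(S^m;x,r)\leq e^nM(S;x,r)^m.
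\end{equation}
The form $P:=x_0^{h-h'}Gf$ is nonzero, has integer coefficients, and has degree $m+h$. Combining \eqref{f} with the $n$-th root of \eqref{G}, and enlarging the constant to absorb the factor $e$, we obtain the theorem.
\end{proof}

\section{Integer Chebyshev constants and essential minima}

In this section, we deduce the rate of convergence. A homogeneous formulation covers both compact subsets of $\CC^d$ and weights on projective space. For a nonempty compact set $E\subset\CC^{d+1}\setminus\{0\}$, we put
$$
\mu_n(E):=\inf\{\|F\|_E:\ F\in\cH_n(\ZZ),\ F\neq0\},\qquad t(E):=\lim_{n\to\infty}\mu_n(E)^{1/n}=\inf_{n\geq1}\mu_n(E)^{1/n}.
$$

\begin{definition}
The set $E$ is called H\"older regular if there are $L>0$ and $0<\kappa\leq1$ such that
$$
M(F;x,\delta)\leq\exp(Ln\delta^\kappa)\,\|F\|_E
$$
for all $n\geq 1$, $F\in\cH_n(\CC)$, $x\in E$, and $0<\delta\leq1/2$.
\end{definition}

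\begin{theorem}\label{rate}
Let $E$ be H\"older regular, and let $R\geq1$ be such that $\|x\|\leq R$ on $E$. Then
$$
t(E)^n\leq\mu_n(E)\leq t(E)^n\exp\left(C\,n^{1-1/d}(\log n)^{1/d}\right),\qquad n\geq2,
$$
where $C$ is effectively computable from $d$, $R$, $L$, and $\kappa$.
\end{theorem}
\begin{proof}
Only the upper bound needs a proof. Write $t=t(E)$. By regularity with $\delta=1/2$ and Lemma \ref{local}(i), a form $F$ of degree $n$ is bounded by $(4Re^L)^n\|F\|_E$ on the unit polydisc. If $F\neq0$ has integer coefficients, this bound is at least $1$. We also have $\mu_n(E)\leq\|x_0^n\|_E\leq R^n$. Thus
\begin{equation}\label{trivial}
1\leq R/t\leq4R^2e^L.
\end{equation}

Let $1\leq h\leq m$, and let $S$ be a nonzero integer form of any degree $p\geq1$. Apply Theorem \ref{main} with $r:=m^{-1/\kappa}/(2R)$, and put $B:=(2m/r)^{C_d(m/h)^{d-1}}$. By homogeneity and regularity, the resulting form $P$ satisfies
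$$
|P(x)|\leq B\,\|x\|^hM(S;x,r\|x\|)^{m/p}\leq BR^he^L\,\|S\|_E^{m/p},\qquad x\in E.
$$
The number $B$ does not depend on $S$. Taking the infimum over $S$ and $p$, we obtain
\begin{equation}\label{step}
\mu_{m+h}(E)\leq Be^L(R/t)^h\,t^{m+h}.
\end{equation}

Given $n\geq2$, let $h:=\lceil n^{1-1/d}(\log n)^{1/d}\rceil$. If $h>n/2$, then $\mu_n(E)\leq R^n\leq(R/t)^{2h}t^n$, and \eqref{trivial} gives the result. If $h\leq n/2$, take $m:=n-h$. Then $\log B\leq C(n/h)^{d-1}\log n\leq Ch$, and the result follows from \eqref{trivial} and \eqref{step}.
\end{proof}

We say that a compact set $K\subset\CC^d$ has {\it H\"older continuous extremal function} if there are $L>0$ and $0<\kappa\leq1$ such that
\begin{equation}\label{HCP}
|p(z)|\leq\exp\left(Ln\operatorname{dist}(z,K)^\kappa\right)\|p\|_K,\qquad z\in\CC^d,\quad\deg p\leq n.
\end{equation}
For nondegenerate intervals and their products, this holds with $\kappa=1/2$ by the Bernstein--Walsh inequality. It also holds for the closure of any nonempty bounded open subanalytic subset of $\RR^d$ (see \cite{PP}).

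\begin{corollary}\label{compact}
If $K\subset\CC^d$ has H\"older continuous extremal function, then
$$
0\leq\frac1n\log\mu_n(K)-\log t(K)\leq C\left(\frac{\log n}n\right)^{1/d},\qquad n\geq2.
$$
In particular, there is an effectively computable absolute constant $C$ such that
$$
t([0,1])^n\leq\mu_n([0,1])\leq n^C\,t([0,1])^n,\qquad n\geq2.
$$
\end{corollary}
\begin{proof}
Let $E:=\{1\}\times K$, so that $\mu_n(E)=\mu_n(K)$, and let $R$ be as in Theorem \ref{rate}. Suppose that $z\in K$ and $\|y-(1,z)\|\leq\delta\leq1/2$. Then $z':=(y_1,\ldots,y_d)/y_0$ satisfies $\|z'-z\|\leq4R\delta$, and $|F(y)|\leq e^{n\delta}|F(1,z')|$ for $F\in\cH_n(\CC)$. By \eqref{HCP}, the set $E$ is H\"older regular, and Theorem \ref{rate} applies.
\end{proof}

We remark that the uniform norm and the $L^2$ norm on $[0,1]$ differ by a factor of at most $n+1$ on polynomials of degree at most $n$. Thus one shortest vector computation for the Hilbert matrix determines the constant with a known error:
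$$
\log t([0,1])=\frac1{2n}\log\min_{0\neq a\in\ZZ^{n+1}}\ \sum_{i,j=0}^n\frac{a_ia_j}{i+j+1}+O\left(\frac{\log n}n\right).
$$

We now turn to heights. Let $\Phi:\CC^{d+1}\setminus\{0\}\to(0,\infty)$ be H\"older continuous on $\{\|x\|=1\}$, with $\Phi(\zeta x)=|\zeta|\Phi(x)$ and $\Phi(\bar x)=\Phi(x)$. The set $E_\Phi:=\{\Phi=1\}$ is H\"older regular, because $|F|\leq\|F\|_{E_\Phi}\Phi^n$ for $F\in\cH_n(\CC)$. Suppose that a point $x\in\PP^d(\overline\QQ)$ has coordinates in a number field $\mathbb K$, generating the fractional ideal $\mathfrak a$. Its height is
$$
h_\Phi(x):=\frac1{[\mathbb K:\QQ]}\Big(\sum_{\sigma:\mathbb K\to\CC}\log\Phi(\sigma x)-\log{\rm N}(\mathfrak a)\Big).
$$
The {\it essential minimum} $\ess(h_\Phi)$ is the infimum of the numbers $c$ for which the set $\{h_\Phi\leq c\}$ is Zariski dense. If $F\in\cH_n(\ZZ)$, then $F(x)\in\mathfrak a^n$. Taking norms, we see that
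\begin{equation}\label{prod}
h_\Phi(x)\geq-\frac1n\log\|F\|_{E_\Phi}\qquad\text{whenever }\ F(x)\neq0.
\end{equation}
It is known that these lower bounds are sharp in the limit, that is,
\begin{equation}\label{dual}
\ess(h_\Phi)=-\log t(E_\Phi).
\end{equation}
This is due to Balla\"y \cite{Ba} when $\log\Phi$ is plurisubharmonic, and follows from the theorem of Qu and Yin \cite{QY} in general. See also \cite{BMQS} for $d=1$.

\begin{corollary}\label{height}
For each $\Phi$ as above, there is a constant $C$ with the following property. For every $0<\epsilon\leq1/2$, there is a nonzero integer form $F$ of degree $n\leq C\epsilon^{-d}\log(1/\epsilon)$ such that
$$
-\frac1n\log\|F\|_{E_\Phi}>\ess(h_\Phi)-\epsilon.
$$
Every algebraic point of height at most $\ess(h_\Phi)-\epsilon$ is a zero of $F$. If $d=1$, there are at most $C\epsilon^{-1}\log(1/\epsilon)$ such points.
\end{corollary}
\begin{proof}
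Let $n$ be the integer part of a sufficiently large constant multiple of $\epsilon^{-d}\log(1/\epsilon)$. By Theorem \ref{rate}, we have $\frac1n\log\mu_n(E_\Phi)<\log t(E_\Phi)+\epsilon$. The assertions follow from \eqref{dual} and \eqref{prod}.
\end{proof}

The Zhang--Zagier height \cite{Za} of $z$ is the sum of the Weil heights of $z$ and $1-z$. It equals $2h_\Phi(1:z)$, where
$$
\Phi(x)^2=\max(|x_0|,|x_1|)\,\max(|x_0|,|x_0-x_1|),
$$
so Corollary \ref{height} applies to it.

We remark that the exponent in Theorem \ref{rate} cannot be improved when $d=1$. Take $\Phi(x):=\max(|x_0|,|x_1|,2|x_0x_1|^{1/2})$ and $E=E_\Phi$. Then $\|x_0^ax_1^b\|_E=4^{-\min(a,b)}$. Since $E$ is invariant under the rotations of each coordinate, the norm of a form is at least the norm of each of its terms. Hence $\mu_n(E)=4^{-\lfloor n/2\rfloor}$, and $\frac1n\log\mu_n(E)-\log t(E)=\frac{\log2}n$ for every odd $n$.

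\section{Small sections on arithmetic varieties}

In this section, we apply the counting argument of Section 2 to an arithmetic variety. The arithmetic Hilbert--Samuel theorem takes the place of Lemma \ref{realroot}. We do not remove repeated factors, and the resulting exponent is $1/(d+1)$.

Let $\cX$ be an integral scheme, flat and projective over $\ZZ$, whose generic fiber is smooth and geometrically connected of dimension $d\geq1$. Let $\cL$ be an ample line bundle on $\cX$ with a smooth, conjugation invariant hermitian metric of positive curvature. The lattice $\Gamma_n:=H^0(\cX,\cL^{\otimes n})$ has rank $an^d+O(n^{d-1})$, with $a>0$. We give $\Gamma_n\otimes\RR$ the supremum norm, with unit ball $B_n$, and normalize the volume so that $\Gamma_n$ has covolume one. The theorem of Gillet and Soul\'e \cite[Section 5]{GS}, together with Gromov's comparison of the $L^2$ and supremum norms given there, states that
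\begin{equation}\label{HS}
\log\vol(B_n)=\gamma\,n^{d+1}+O(n^d\log n)
\end{equation}
for a real constant $\gamma$.

For large $n$, let $\mu_n$ be the least norm of a nonzero element of $\Gamma_n$, and let $t:=\lim\mu_n^{1/n}=\inf\mu_n^{1/n}$. By Balla\"y's theorem \cite{Ba}, the number $-\log t$ is the essential minimum of the height associated with $\cL$. In particular, $t>0$.

\begin{theorem}\label{variety}
There is a constant $C$, depending on $\cX$, $\cL$, and the metric, such that
$$
0\leq\frac1n\log\mu_n-\log t\leq C\left(\frac{\log n}n\right)^{1/(d+1)}
$$
for all sufficiently large $n$.
\end{theorem}
\begin{proof}
Let $\lambda_{n,i}$ be the successive minima of $\Gamma_n$. They are at least $t^n$, and the ring $\bigoplus_n\Gamma_n$ is finitely generated. Hence there is $c>|\log t|$ such that $e^{-cn}\leq\lambda_{n,i}\leq e^{cn}$ for all large $n$ and all $i$. Set
$$
u_n(s):=n^{-d}\,\#\{i:\ \lambda_{n,i}\leq e^{ns}\}.
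$$
From \eqref{Mink} and \eqref{HS}, we obtain
\begin{equation}\label{mass2}
\int_{-c}^cu_n(s)\,ds=\frac1{n^d}\sum_i\Big(c-\frac{\log\lambda_{n,i}}n\Big)=ca+\gamma+O\left(\frac{\log n}n\right).
\end{equation}

Fix an admissible flag in $\cX_\CC$, and let $\nu$ be the associated valuation on sections \cite[Section 1]{LM}. It is additive on products, and it takes exactly $\dim V$ values on the nonzero elements of a subspace $V\subset\Gamma_n\otimes\CC$. These values lie in $\{0,\ldots,bn\}^d$, for an integer $b$ independent of $n$. As in the proof of \eqref{mono}, Lemma \ref{sumset} gives
\begin{equation}\label{mono2}
u_{kn}(s)\geq u_n(s)-C/n,\qquad k\geq1,\quad s\in\RR.
\end{equation}

Now let $\log t<s<c$, and put $\theta:=(s-\log t)/(4c)\in(0,1/2)$. For large $N$, take a nonzero section of least norm in degree $N-\lfloor\theta N\rfloor$. Multiply it by a maximal linearly independent family in $\Gamma_{\lfloor\theta N\rfloor}$ whose members have norm at most $e^{c\theta N}$. The products are linearly independent. Since $(1-\theta)\log t+c\theta<s$, their norms are at most $e^{Ns}$ when $N$ is large. Therefore
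\begin{equation}\label{cone}
\liminf_{N\to\infty}u_N(s)\geq a\left(\frac{s-\log t}{4c}\right)^d.
\end{equation}

Fix a large $n$ and put $s_n:=\frac1n\log\mu_n\in[\log t,c]$. By \eqref{mass2},
$$
\limsup_{k\to\infty}\int_{-c}^c(u_{kn}(s)-u_n(s))\,ds\leq C\,\frac{\log n}n.
$$
On $(\log t,s_n)$ we have $u_n=0$, and there we use \eqref{cone} and Fatou's lemma. On the rest of $[-c,c]$ we use \eqref{mono2}. This yields
$$
\frac{a\,(s_n-\log t)^{d+1}}{(d+1)(4c)^d}\leq C\,\frac{\log n}n,
$$
and the theorem follows.
\end{proof}

\end{document}
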